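\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Infinite Randomness on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the strong-disorder renormalization group, with the maximum rule, for
the random transverse-field Ising model on $\ZZ^d$. We prove that its critical
dynamical exponent is infinite in every dimension $d\ge2$, however weak the
initial disorder: the last energy scale in a box of side $L$ is at most
$\exp\{-(\log L)^\gamma\}$, with $\gamma>1$. Thus there is no dimension above
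which this renormalization group has conventional dynamical scaling, in
agreement with the simulations of Motrunich, Mau, Huse and Fisher
({\em Phys.\ Rev.\ B} {\bf 61} (2000)) and of Kov\'acs and Igl\'oi
({\em Phys.\ Rev.\ B} {\bf 83} (2011)). The proof is a multi-scale construction
in which rare regions of one scale are attached to critical clusters of the
next. It also shows that critical greedy lattice animals have superlogarithmic
weight in every dimension.
\end{abstract}

\section{Introduction}

Much of what is believed about disordered quantum ferromagnets comes from the
decimation procedure of Ma, Dasgupta and Hu \cite{MDH}, known as the
strong-disorder renormalization group; see \cite{IM} for a review. The same
procedure is used for the contact process in a random environment \cite{HIV}.
Fisher \cite{Fi} solved it for the transverse-field Ising chain. He found that
the critical flow goes to \emph{infinite randomness}: the energy scale at length
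$L$ is not a power $L^{-z}$, but is of order $e^{-c\sqrt L}$, so that the
dynamical exponent $z$ is infinite. This property is the usual justification for
the procedure. In one dimension it can be read off the extrema of a random walk,
which has also allowed rigorous work on related models \cite{CGH}.

In higher dimensions decimation changes the graph, and no solution is known.
Motrunich, Mau, Huse and Fisher \cite{MMHF} found infinite randomness
numerically for $d=2$, with indications for $d=3$. Kov\'acs and Igl\'oi
\cite{KI1,KI2} did so for $d=3,4$ and argued that it persists in all finite
dimensions. The alternative is a critical point with finite $z$, at least for
large $d$. The standard rare-region argument only gives a finite lower bound on
$z$, and the fluctuation argument of \cite{CCFS} does not decide the matter. In
this paper we exclude the alternative.

Here is the model. Fix $d\ge2$. The sites and edges of $\ZZ^d$ carry fields
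$h_x$ and couplings $\lambda J_e$, where $\lambda>0$ is a parameter, and $(h_x)$
and $(J_e)$ are independent i.i.d.\ families of positive bounded random
variables. We assume that $J_e$ has a density and that $\log h_x$ has finite
moments of all orders. This covers the usual numerical choices, in which $J_e$
is uniform on $[0,1]$ and $h_x$ is uniform or constant. Put
\[
r_x=-\log h_x,\qquad \ell_e=-\log(\lambda J_e),
\]
with $\ell_{xy}=\infty$ if $x$ and $y$ are not adjacent. In
$\Lambda_L=[-L,L]^d\cap\ZZ^d$, find the smallest of all the numbers $r_x$ and
$\ell_{xy}$, breaking ties by any fixed rule. Call it the \emph{level}, and do
the following.
\begin{itemize}
\item If it is $\ell_{xy}$, fuse $x$ and $y$ into one site $w$, with
\[
r_w=r_x+r_y-\ell_{xy},\qquad \ell_{wv}=\min\{\ell_{xv},\ell_{yv}\}.
\]
\item If it is $r_x$, remove $x$, and replace every $\ell_{yv}$ by
\[
\min\{\ell_{yv},\ \ell_{yx}+\ell_{xv}-r_x\}.
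\]
\end{itemize}
Repeat until no site is left. This is the procedure with the \emph{maximum rule}
used in \cite{MMHF,KI1,KI2}. The successive levels are non-decreasing. Let $T_L$
be the last one; $e^{-T_L}$ is the gap that the procedure assigns to the box.
Let $u_L$ be the level at which the site containing the origin is removed. In
the ordered phase the origin has a positive chance to escape removal, so the
critical point is
\[
\lambda_c=\inf\Big\{\lambda>0:\ \PP_\lambda\big(\sup\nolimits_L u_L=\infty\big)>0\Big\}.
\]
We check in Section~\ref{s:chains} that $0<\lambda_c<\infty$.

\begin{theorem}\label{main}
For each $d\ge2$ there is $\gamma=\gamma(d)>1$ such that, at
$\lambda=\lambda_c$, almost surely
\begin{equation}\label{e:main}
T_L\ge(\log L)^{\gamma}\qquad\text{for all large }L.
\end{equation}
Moreover, for every $z<\infty$ and every $\lambda<\lambda_c$ close enough to
$\lambda_c$, almost surely $T_L\ge z\log L$ for all large $L$.
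\end{theorem}

The first statement says that $z=\infty$ at $\lambda_c$. The second says that
the dynamical exponent of the Griffiths phase diverges as
$\lambda\uparrow\lambda_c$. The theorem has two limitations. It concerns the
renormalization group itself, and not the spectrum of the quantum Hamiltonian.
Also, simulations suggest that $T_L$ grows like a power of $L$, which we do not
prove.

The idea of the proof is as follows. Suppose that a small region which survives
up to level $s$ has probability about $n^{-d}$. At $\lambda_c$, clusters of
diameter $n$ have at least polynomial probability. We show that attaching $k$
such regions to a suitable tree inside the cluster produces the level $ks$,
essentially without loss. Each region can be attached at about $n$ places, so
its effective probability is $n^{-(d-1)}$. The cost per unit of level therefore
drops by a fixed factor, and the construction can be repeated.

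The same argument applies to greedy lattice animals, where it gives a lower
bound in the critical case not covered by Dembo, Gandolfi and Kesten \cite{DGK};
see Theorem~\ref{animals}.

Several tools are borrowed. The growth model of Section~\ref{s:growth}, its
pruning and the counting of degrees come from the algorithm of Goemans and
Williamson \cite{GW} for prize-collecting Steiner trees. A related geometric
form of the decimation appears in \cite{KI2}. Lemma~\ref{l:AL} follows Aizenman
and Lebowitz \cite{AL}, and the induction in Proposition~\ref{p:crit}, which
tolerates a bounded number of bad regions, follows von Dreifus and Klein
\cite{DK}. Bridges and the insertion of patterns are classical for self-avoiding
walks \cite{HW,Ke}.

Section~\ref{s:growth} identifies the decimation with a growth model.
Section~\ref{s:chains} shows that this model has large clusters at $\lambda_c$.
Section~\ref{s:ren} defines the objects used at each scale, and
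Section~\ref{s:proof} proves Theorem~\ref{main}. Lattice animals are treated in
Section~\ref{s:app}.

\section{A growth model}\label{s:growth}

Let $G$ be a finite graph with positive numbers $r_x$ and $\ell_e$. At each time
$u\ge0$ its sites are partitioned into \emph{clusters}. Each cluster has a
\emph{budget}, and each site $x$ has a \emph{radius} $g_x(u)$. Initially the
clusters are the singletons, $\{x\}$ has budget $r_x$, and all radii are zero.

A cluster is \emph{live} if its budget is positive and \emph{dead} otherwise;
its sites are called live or dead accordingly. The budget of a live cluster
decreases at rate $1$, and the radii of its sites increase at rate $1/2$. An
edge $xy$ between different clusters has \emph{slack}
$\ell_{xy}-g_x(u)-g_y(u)$. When this reaches zero the edge is \emph{used}: the
two clusters merge and their budgets are added. Simultaneous mergers are
performed one at a time. Edges inside a cluster have slack zero. Notice that a
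dead site becomes live again if a live cluster absorbs it.

Write $T(G)$ for the time at which the last cluster dies, and $g^G_x$ for the
final radius of $x$. A subset of $\ZZ^d$ stands for the subgraph that it
induces. We shall use three immediate properties.

\smallskip
\noindent(a) The time integral of the number of live clusters is $\sum_xr_x$,
and $2g_x^G\le T(G)\le\sum_xr_x$.

\noindent(b) If $S$ is a cluster at time $u$, then up to that time it has
evolved as the process on the subgraph of $G$ induced by $S$. Deleting an edge
that is never used changes nothing.

\noindent(c) For each edge $xy$ we have $g_y^G\ge g_x^G-\ell_{xy}$, because $x$
and $y$ grow together once $g_x\ge\ell_{xy}$.

\begin{lemma}\label{l:equiv}
After all decimation steps of level at most $u$, the remaining sites correspond
to the live clusters at time $u$. Each such site is contained in its cluster,
and its value of $r$ is $u$ plus the budget. In particular $T_L=T(\Lambda_L)$,
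and $u_L$ is at most the sum of $r_x$ over the final cluster of the origin.
\end{lemma}

\begin{proof}
For live clusters $S\ne S'$, let $\rho(S,S')$ be the least total slack of a path
between them. Let $\bar\rho(S,S')$ be the same minimum over paths that meet no
other live cluster. We prove the correspondence together with
\begin{equation}\label{e:inv}
\rho(S,S')\le\ell_{SS'}-u\le\bar\rho(S,S'),
\end{equation}
where $\ell_{SS'}$ is the current value in the decimation. Both hold at time
zero.

Between mergers and deaths, $\rho$ decreases at rate at least $1$ and $\bar\rho$
at rate exactly $1$. The absorption of a dead cluster leaves $\rho$ unchanged
and cannot decrease $\bar\rho$. So \eqref{e:inv} persists.

Now take the decimation steps of level $u$ one at a time. If $\ell_{SS'}=u$, then
$\rho(S,S')=0$, so $S$ and $S'$ merge at time $u$. The rule for $r$ adds their
budgets, and \eqref{e:inv} is preserved by taking minima. If $r_S=u$, then $S$
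has no budget and we declare it dead. The new values of $\ell-u$ are
\[
\min\{\ell_{S'S''}-u,\ (\ell_{S'S}-u)+(\ell_{SS''}-u)\}.
\]
The quantity $\bar\rho$ is updated by the same formula, and $\rho$ satisfies the
triangle inequality, so \eqref{e:inv} is again preserved. When no step of level
$u$ is left, all remaining budgets and all values of $\bar\rho$ are positive.
Hence no death and no merger of live clusters has been missed.
\end{proof}

\begin{lemma}\label{l:mono}
Let $G$ be a subgraph of $G'$, with $r'_x\ge r_x$ and $\ell'_e\le\ell_e$ on $G$.
At every time, each cluster of $G$ is contained in a cluster of $G'$, and each
site that is live in $G$ is live in $G'$. Hence $g'_x(u)\ge g_x(u)$ and
$T(G')\ge T(G)$.
\end{lemma}

\begin{proof}
We prove the inclusion together with the following statement: the budget of a
cluster of $G'$ is at least the sum of the budgets of the clusters of $G$ that
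it contains. As long as both hold, live sites of $G$ are live in $G'$ and
$g'\ge g$. The inequality persists between mergers, since a positive sum of
budgets decreases at rate at least $1$. Mergers in $G'$ preserve both
statements. When an edge $xy$ is used in $G$ we have
$g'_x+g'_y\ge\ell'_{xy}$, so its ends are in one cluster of $G'$.
\end{proof}

\section{The critical environment. Chains}\label{s:chains}

Let $r_-$ be a deterministic lower bound for the $r_x$. For large $\lambda$, the
edges with $\ell_e\le r_--1$ percolate. They are all contracted before any site
is removed, and a site formed in this way from $j$ original sites has
$r\ge r_-+j-1$. Later fusions do not decrease $r$. Thus $\lambda_c<\infty$.

Adding one constant to all the $r_x$ and $\ell_e$ adds it to all levels. We
therefore assume from now on that $\lambda\le\lambda_c+1$ and that all $r_x$ and
$\ell_e$ are positive. Since $\ell_e$ has a density, the probability of an event
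that depends on finitely many of these variables is continuous in $\lambda$.

\medskip
\noindent{\bf Notation.} Distances and diameters refer to the supremum norm, and
$|\cdot|_2$ is the Euclidean norm. Positive constants $c,C$ may depend on $d$
and on the laws of the variables. We set
\[
B=(d+1)^2+2,\qquad A=2Bd.
\]

\begin{definition}
A finite set $S\subset\ZZ^d$ is \emph{spanned} if the process on $S$ ends with a
single cluster. An edge $xy$ joining disjoint spanned sets $S\ni x$ and
$S'\ni y$ has \emph{gap} $(\ell_{xy}-g^S_x-g^{S'}_y)^+$.

A \emph{chain} is a sequence of disjoint spanned sets $S_1,\dots,S_j$, $j\ge1$,
with an edge from each set to the next. Its \emph{cost} is the sum of the gaps
of these edges. It is an \emph{$n$-chain} if its cost is at most $1$ and its
union has diameter in $[n,2n]$. We write $\pi_n(\lambda)$ for the probability
that the origin belongs to an $n$-chain.
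\end{definition}

By (b), the final clusters of the process on any finite set are spanned.

\begin{lemma}\label{l:AL}
A spanned set of diameter at least $n$ contains a spanned set with diameter in
$[n,2n]$. A chain of cost at most $1$ and diameter at least $n$ contains an
$n$-chain.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:mono}, two spanned sets joined by an edge of gap zero have a
spanned union. Conversely, if a spanned set is partitioned into two or more
spanned sets, some edge between them has gap zero, since otherwise they would
evolve separately for ever. So a spanned set can be built from singletons by
uniting two adjacent spanned sets at a time. The first set of diameter at least
$n$ so obtained has diameter at most $2n$.

For a chain, apply this to one of its sets if that set has diameter at least
$n$. If there is no such set, take the shortest initial part of the chain that
has diameter at least $n$.
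\end{proof}

\begin{lemma}\label{l:step}
The following holds for all $n$ larger than a constant depending on $d$. Let
$V,W\subset\ZZ^d$, with $|W|<3B$ and $r_x\le n$ on $V$. Suppose that every site
of every $n$-chain in $V$ is within distance $4n$ of $W$. Then $V$ contains no
$n^B$-chain.
\end{lemma}

\begin{proof}
Consider first a chain in $V$ of cost $t$, whose sets have diameter at most $w$,
where $w\ge n$. We claim that
\begin{equation}\label{e:diam}
\text{its diameter is at most }Cw(1+t).
\end{equation}
Cut space into slabs of width $5w$, orthogonal to a coordinate that realizes the
diameter. Each slab crossed by the chain contains a run of consecutive sets
whose union has diameter at least $n$. By Lemma~\ref{l:AL}, this run costs more
than $1$ unless the slab is within distance $4n$ of $W$. So at most $t+C$ slabs
are crossed, which gives \eqref{e:diam}.

Now let $S\subset V$ be spanned, with diameter at least $n$. Starting from its
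singletons, unite sets joined by an edge of gap zero as long as this can be done
with all diameters smaller than $n$. Call the resulting sets \emph{grains}. Call
a grain a \emph{source} if an edge of gap zero joins it to another grain. Two
grains so joined form an $n$-chain, so sources lie within distance $4n$ of $W$.

Run the process on $S$. Put $t(P)=0$ if the grain $P$ is a source. Otherwise let
$t(P)$ be the first time at which an edge leaving $P$ is used. Up to time
$t(P)$, the grain evolves on its own. Suppose that $P$ is not a source, and that
the edge used at time $t(P)$ joins $y\in P$ to $x\in P'$. Its gap is positive
and is at most
\[
g_x(t(P))-g_x^{P'}\le\tfrac12\big(t(P)-t(P')\big)^+.
\]
Hence $t(P')<t(P)$. By induction, $P$ is joined to a source by a chain of grains
of cost at most $t(P)/2$. So \eqref{e:diam} gives
\begin{equation}\label{e:speed}
P\text{ lies within distance }Cn\,(1+t(P))\text{ of }W.
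\end{equation}

A grain has total budget at most $n^{d+1}$. At time $n^{d+1}$, therefore, all
grains with $t(P)>n^{d+1}$ are dead. By \eqref{e:speed}, the other grains have
total budget at most $n(Cn^{d+2})^d\le Cn^{B-2}$. By (a), the process ends by
time $Cn^{B-2}$. Applying \eqref{e:speed} again, $S$ lies within distance
$Cn^{B-1}$ of $W$. As $S$ is connected and $|W|<3B$, its diameter is at most
$Cn^{B-1}$.

We may now apply \eqref{e:diam} with $w=Cn^{B-1}$ to any chain in $V$ of cost at
most $1$. Its diameter is at most $Cn^{B-1}<n^B$.
\end{proof}

\begin{proposition}\label{p:crit}
We have $\lambda_c>0$, and $\pi_n(\lambda_c)\ge n^{-A}$ for all large $n$.
\end{proposition}

\begin{proof}
Call a site bad if it belongs to an $n$-chain. Sites at mutual distances larger
than $4n$ are bad independently. Apply Lemma~\ref{l:step} with
$V=\Lambda_{2n^B}$, taking for $W$ a maximal family of bad sites of $V$ at such
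distances. This gives
\[
\pi_{n^B}\le\big(5^dn^{Bd}\pi_n\big)^{3B}+5^dn^{Bd}\,\PP(r_0>n).
\]
Since $A=2Bd$ and $r_0$ has all moments, there is $n_*$, independent of
$\lambda$, such that for $n\ge n_*$ the bound $\pi_n<n^{-A}$ implies
$\pi_{n^B}<n^{-AB}$.

Suppose that $\pi_n(\lambda)<n^{-A}$ for some $n\ge n_*$, and put
$n_j=n^{B^j}$. If the origin belongs to a spanned set with diameter in
$[n_j,n_{j+1})$, then some site of $\Lambda_{n_{j+1}}$ belongs to an
$n_j$-chain. This has probability at most $3^dn_j^{-Bd}$, which is summable.
Hence the spanned sets that contain the origin almost surely have bounded
diameter, and $\sup_Lu_L<\infty$ by Lemma~\ref{l:equiv}.

An $n$-chain through the origin needs an edge of $\Lambda_{2n}$ with
$\ell_e\le1+\sum_{x\in\Lambda_{2n}}r_x$. So $\pi_{n_*}(\lambda)\to0$ as
$\lambda\to0$, and $\lambda_c>0$. Finally, if $\pi_n(\lambda_c)<n^{-A}$ for some
$n\ge n_*$, the same inequality holds in a neighbourhood of $\lambda_c$. This
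contradicts the definition of $\lambda_c$.
\end{proof}

\begin{remark}
This is the only use of the definition of $\lambda_c$. The same proof applies at
the possibly smaller threshold at which the final cluster of the origin becomes
unbounded with positive probability. So Theorem~\ref{main} holds there too.
\end{remark}

\section{Renormalization}\label{s:ren}

\subsection{Spines}

Budget given to an arbitrary site of a cluster may be spent with no effect far
away. We now find a tree inside the cluster on which no budget is wasted.

Consider a tree with two marked sites $a,b$, possibly equal, called its
\emph{terminals}. For a subtree $S$, let $\deg S$ be the number of edges of the
tree that leave $S$, plus $\mathbf 1_{a\in S}+\mathbf 1_{b\in S}$. Writing
$\deg x=\deg\{x\}$, we have
\begin{equation}\label{e:deg}
\deg S-2=\sum_{x\in S}(\deg x-2).
\end{equation}
This vanishes when $S$ is the whole tree. We call the tree \emph{taut} if the
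process on it uses every edge, and every dead cluster $S$, at every time, has
$\deg S\ge2$. A single site is taut.

\begin{lemma}\label{l:taut}
If $a$ and $b$ end in the same cluster of $G$, then $G$ contains a taut tree
with terminals $a,b$, on which their final radii are $g_a^G$ and $g_b^G$.
\end{lemma}

\begin{proof}
By (b), we may keep only that cluster and its used edges, which form a tree.
Suppose that at some time a dead cluster $S$ has $\deg S<2$. It is not the whole
tree, so it has one outgoing edge and contains no terminal. Its only effect on
the rest of the tree is to add a zero budget when that edge is used. We can thus
delete $S$ without changing the remaining process. Repeat until the tree is
taut.
\end{proof}

\begin{definition}
A \emph{spine} from $a$ to $b$ consists of disjoint taut trees
$\cT_1,\dots,\cT_j$ in $\ZZ^d$, with terminals $a_i,b_i$, such that $a_1=a$,
$b_j=b$, and $f_i=b_ia_{i+1}$ is an edge for $i<j$. Its \emph{value} is
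\[
\sum_{i=1}^j\big(g_{a_i}^{\cT_i}+g_{b_i}^{\cT_i}\big)-\sum_{i=1}^{j-1}\ell_{f_i}.
\]
We also regard it as a single tree $\cT$, which includes the edges $f_i$ and has
terminals $a,b$.
\end{definition}

Joining two disjoint spines end to end by an edge $f$ adds their values and
subtracts $\ell_f$. By Lemma~\ref{l:taut}, any two sites of a chain of cost at
most $1$ are joined, inside the chain, by a spine of value at least $-1$.

\begin{lemma}[Attachment]\label{l:attach}
Let $\cT$ be a spine from $a$ to $b$ with value $v$. Let $H_1,\dots,H_k$,
$k\ge0$, be finite sets, disjoint from each other and from $\cT$. For each $l$,
let $e_l$ be an edge that joins $o_l\in H_l$ to a site of $\cT$. Let $G$ be the
graph formed by $\cT$, the graphs $H_l$ and the edges $e_l$, and put
\[
v'=v+2\sum_{l=1}^k\big(g_{o_l}^{H_l}-\ell_{e_l}\big).
\]
Then $g^G_a+g^G_b\ge v'$, and $G$ contains a spine from $a$ to $b$ with value at
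least $v'$.
\end{lemma}

\begin{proof}
Let $G^0$ be $G$ without the edges $e_l$ and $f_i$. We compare the numbers of
live clusters in $G$ and $G^0$. By (a), their time integrals are equal.

\emph{Clusters that meet $\cT$.} In either process, such a cluster $S$ meets
$\cT$ in a subtree, whose degree in $\cT$ we denote by $\deg S$. For a cluster
of $G^0$, this is also its degree in its own tree $\cT_i$. Let $K(u)$ be the
number of live clusters of $G$ that meet $\cT$. By \eqref{e:deg},
\begin{equation}\label{e:count}
K(u)=\frac12\sum_{S\text{ live}}\deg S
+\frac12\sum_{x\in\cT,\ x\text{ dead}}(\deg x-2).
\end{equation}
The same formula holds for the corresponding number $K^0(u)$ in $G^0$.

The first term in \eqref{e:count} is the rate at which the edges of $\cT$ are
being covered, plus the rate of growth of $g_a+g_b$. In $G$ its integral is
\[
\sum_{e\in\cT}\ell_e-\sigma+g_a^G+g_b^G,
\]
where $\sigma\ge0$ is the total final slack of the edges of $\cT$. In $G^0$
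every edge of every $\cT_i$ is used, so the integral is
\[
\sum_i\Big(\sum_{e\in\cT_i}\ell_e+g_{a_i}^{\cT_i}+g_{b_i}^{\cT_i}\Big)
=\sum_{e\in\cT}\ell_e+v.
\]
By Lemma~\ref{l:mono}, the sites of $\cT$ that are dead in $G$ form a union of
dead clusters of $G^0$. By tautness and \eqref{e:deg}, every dead cluster of
$G^0$ contributes a non-negative amount to the second term in \eqref{e:count}.
So that term is no larger in $G$ than in $G^0$, and
\begin{equation}\label{e:in}
\int_0^\infty(K-K^0)\,du\le g_a^G+g_b^G-\sigma-v.
\end{equation}

\emph{Clusters that miss $\cT$.} Let $M(u)$ and $M^0(u)$ count the live ones. A
live cluster of $G$ that misses $\cT$ lies in some $H_l$. By (b) and
Lemma~\ref{l:mono}, it is contained in a live cluster of $G^0$. Since the
partition of $G^0$ is the finer one, the two clusters coincide.

Once the radius of $o_l$ in $G^0$ has reached $\ell_{e_l}$, the cluster of $o_l$
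in $G$ meets $\cT$. From then on, the cluster of $o_l$ in $G^0$ is counted in
$M^0$ whenever it is live, and is never counted in $M$. It is live for a further
total time $2(g^{H_l}_{o_l}-\ell_{e_l})$. Therefore
\begin{equation}\label{e:out}
\int_0^\infty(M-M^0)\,du\le-2\sum_l\big(g_{o_l}^{H_l}-\ell_{e_l}\big)^+.
\end{equation}

The left sides of \eqref{e:in} and \eqref{e:out} add up to zero. Hence
$g_a^G+g_b^G-\sigma\ge v'$, which proves the first assertion.

Each $\cT_i$ ends inside one cluster of $G$. So the final clusters that meet
$\cT$ form a sequence from $a$ to $b$, joined by the unused edges $f_i$. Apply
Lemma~\ref{l:taut} in each of them, taking as terminals $a$, $b$ and the ends of
these edges. The resulting spine has value $g_a^G+g_b^G-\sigma$.
\end{proof}

Taking $k=0$, and using (a) and Lemma~\ref{l:mono}, we see that
\begin{equation}\label{e:T}
T_L\text{ is at least the value of any spine in }\Lambda_L.
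\end{equation}

\subsection{Bridges}

In this subsection $\lambda=\lambda_c$.

\begin{definition}
Let $\nu$ be a unit vector of $\mathbb R^d$. A spine from $a$ to $b$ is a
\emph{$\nu$-bridge} if
$\langle a,\nu\rangle\le\langle x,\nu\rangle\le\langle b,\nu\rangle$ for all its
sites $x$. Its \emph{span} is $\langle b-a,\nu\rangle$. We set
\[
Q(m,s)=\inf_\nu\PP\big(\Lambda_m\text{ contains a $\nu$-bridge of value at least }s\big).
\]
\end{definition}

\begin{lemma}\label{l:base}
For all large $n$ and all $\nu$, with probability at least $cn^{-A}$ the box
$\Lambda_{2n}$ contains a $\nu$-bridge with value at least $-1$ and span at
least $n/\sqrt d$.
\end{lemma}

\begin{proof}
Any vector of supremum norm at least $n$ has an image, under a symmetry of the
lattice, whose scalar product with $\nu$ is at least $n/\sqrt d$. So, by
Proposition~\ref{p:crit}, with probability at least $n^{-A}/(2^dd!)$ the origin
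belongs to an $n$-chain on which $\langle\cdot,\nu\rangle$ varies by that
amount. Join a minimizer to a maximizer by a spine of value at least $-1$ inside
the chain.
\end{proof}

\begin{lemma}\label{l:start}
There are $D,\eta>0$ with $\PP(\ell_e\le D)>0$ and $\PP(r_x\ge D+\eta)>0$.
Consequently, for every $s$ there is $m$ with $Q(m,s)>0$.
\end{lemma}

\begin{proof}
Otherwise, since $\ell_e$ has no atoms, there is $r_*$ with
$r_x\le r_*<\ell_e$ almost surely. Then no edge is ever used, and spanned sets
are singletons. An $n$-chain contains a self-avoiding path of $n$ edges with
$\sum(\ell_e-r_*)\le1$. Thus, for every $t>0$,
\[
\pi_n\le|\Lambda_{2n}|\,e^t\,\big(2d\,\EE e^{-t(\ell_e-r_*)}\big)^n.
\]
For large $t$ this contradicts Proposition~\ref{p:crit}.

A straight segment of $j$ sites, with $r_x\ge D+\eta$ and $\ell_e\le D$
throughout, is a spine made of singletons. Its value is at least $j\eta$.
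Suitably oriented, it is a $\nu$-bridge for any $\nu$.
\end{proof}

We shall attach bridges inside round balls, because a large ball looks like a
half-space from each point of its boundary. Put $R=m^3$ and
$\cB=\{x\in\ZZ^d:|x|_2\le R\}$.

\begin{lemma}\label{l:ball}
There is a constant $C_0$ such that, for all large $m$, all $s$, and every
$y\in\cB$ with a neighbour outside $\cB$,
\[
\PP\big(g_y^{\cB}\ge s/2-C_0\big)\ge c\,m^{-d}\,Q(m,s).
\]
\end{lemma}

\begin{proof}
Let $\nu=-y/|y|_2$. Choose $y'\in\ZZ^d$ with $|y'-y|_2\le C$ and
$\langle y'-y,\nu\rangle\ge1$. If $x\in y'+\Lambda_{2m}$ and
$\langle x-y',\nu\rangle\ge0$, then
\[
|x|_2^2\le|y|_2^2-2|y|_2+Cm^2\le R^2,
\]
so $x\in\cB$.

By Lemma~\ref{l:attach}, a $\nu$-bridge $\cT$ of value at least $s$ has
$g_a^{\cT}\ge s/2$ or $g_b^{\cT}\ge s/2$. The symmetry $x\mapsto-x$ exchanges
these cases. Hence, for some fixed position of $a$, the first case occurs in
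$\Lambda_m$ with probability at least $Q(m,s)/(2|\Lambda_m|)$. Translating that
position to $y'$ puts the bridge inside $\cB$. By Lemma~\ref{l:mono},
\[
\PP\big(g^{\cB}_{y'}\ge s/2\big)\ge cm^{-d}Q(m,s).
\]
Decreasing the absolute value of a coordinate keeps a site in $\cB$, so $y$ and
$y'$ are joined in $\cB$ by a path of bounded length. By Harris' inequality and
Lemma~\ref{l:mono}, requiring also $\ell_e\le D$ on this path costs at most a
constant factor. Property (c) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{The critical point}

Let $\lambda=\lambda_c$, and set
\[
k=8dA,\qquad\kappa=k-A,\qquad m(n)=\lfloor n^{1/(20d)}\rfloor.
\]
Denote by $\mathbf H(n,s)$ the statement
\[
Q(m(n),s)\ge n^{-d+1/4}.
\]

\begin{lemma}[Induction step]\label{l:main}
If $n$ and $s$ exceed suitable constants, then $\mathbf H(n,s)$ implies
$\mathbf H(n^\kappa,(k-1)s)$.
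\end{lemma}

\begin{proof}
Fix $\nu$, and take $m=m(n)$ in the definition of $R$ and $\cB$. A \emph{socket}
is a translate $H$ of $\cB$ contained in $\Lambda_{3n}$, together with an edge
$e$ from a site $o\in H$ to the complement of $H$. By Lemma~\ref{l:ball}, the
event
\[
\{g_o^H\ge s/2-C_0,\ \ell_e\le D\}
\]
has probability at least $cn^{-d+1/4-1/20}\ge n^{-d}$. Using an independent coin
for each socket, choose a sub-event of probability exactly $n^{-d}$. We call the
socket \emph{charged} when this sub-event occurs.

Call a $k$-tuple of sockets $(H_l,e_l)$ \emph{available} if its balls are at
mutual distances larger than $2$ and there is a $\nu$-bridge
$\cT\subset\Lambda_{2n}$, of value at least $-1$, such that:
\begin{itemize}
\item $\cT$ is disjoint from the balls and contains the outer end of every $e_l$;
\item the balls lie between the two hyperplanes orthogonal to $\nu$ through the
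terminals of $\cT$.
\end{itemize}
Let $Z$ be the number of available tuples all of whose sockets are charged. If
$Z>0$, Lemma~\ref{l:attach} gives a $\nu$-bridge in $\Lambda_{3n}$ with value at
least
\begin{equation}\label{e:value}
-1+k(s-2C_0-2D)\ge(k-1)s.
\end{equation}

\emph{The mean of $Z$.} Consider a bridge $\cT$ as in Lemma~\ref{l:base}. It is
connected, so it has at least $cn/R$ sites whose scalar products with $\nu$
differ by at least $5R$ from each other and from those of the terminals. From
each of these sites draw a ray orthogonal to $\nu$; here we use $d\ge2$. Move
the centre of a translate of $\cB$ in from infinity, along a lattice path within
distance $d$ of the ray. Stop one step before the ball first meets $\cT$. The
ball is then disjoint from $\cT$ and adjacent to it, so it defines a socket. Any
$k$ of these sockets form an available tuple.

Whether a given tuple is available depends only on the sites outside its balls
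and on the edges between such sites. It is therefore independent of the $k$
charges, which are also independent of each other. Hence
\begin{equation}\label{e:mean}
\EE Z\ge c\,n^{-A}\,(n/R)^k\,n^{-dk}.
\end{equation}

\emph{The size of $Z$.} Let $Y$ be the total number of charged sockets, so that
$Z\le Y^k\le n^C$. Classify the sockets by the position of the edge relative to
the ball, and by the centre modulo $4R$. This gives at most $CR^{2d}$ classes.
Each has at most $Cn^d$ members, which are charged independently with
probability $n^{-d}$. So a class has at least $\log n$ charged members with
probability at most $(C/\log n)^{\log n}$. Outside an event whose probability
decays faster than any power of $n$, we thus have
$Z\le(CR^{2d}\log n)^k$.

Together with \eqref{e:mean} and $R^{2d+1}\le n^{3/8}$, this yields
\[
\PP(Z>0)\ge c\,n^{-A-dk}\Big(\frac{n}{R^{2d+1}\log n}\Big)^k
\ge n^{-A-k(d-1/2)},
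\]
uniformly in $\nu$. Finally,
\[
\kappa\big(d-\tfrac14\big)-A-k\big(d-\tfrac12\big)=A\big(d-\tfrac34\big)>0,
\]
and $m(n^\kappa)\ge3n$ because $\kappa>20d$. In view of \eqref{e:value}, the
lemma follows.
\end{proof}

Fix a large $s_0$. By Lemma~\ref{l:start}, $\mathbf H(n_0,s_0)$ holds for all
large $n_0$. Lemma~\ref{l:main} then gives $\mathbf H(n_j,s_j)$ for
\[
n_j=n_0^{\kappa^j},\qquad s_j=(k-1)^js_0,\qquad j\ge0.
\]
Let $n_j^2\le L<n_{j+1}^2$. The box $\Lambda_L$ contains at least
$c(L/m(n_j))^d$ disjoint translates of $\Lambda_{m(n_j)}$. By \eqref{e:T},
\[
\PP(T_L<s_j)\le\exp\{-cL^dn_j^{-d}\}\le\exp\{-cL^{d/2}\}.
\]
Since $\log L\le2\kappa^{j+1}\log n_0$, the Borel--Cantelli lemma gives
\eqref{e:main} for every $\gamma<\log(k-1)/\log\kappa$. This ratio depends only
on $d$, and it exceeds $1$ because $\kappa<k-1$.

\subsection{Approaching the critical point}

Fix a large $j$, and write $n=n_j$, $s=s_j$ and $m=m(n)$. Let $\nu$ be the first
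coordinate vector. By continuity, for $\lambda$ close to $\lambda_c$ the box
$\Lambda_m$ contains a $\nu$-bridge of value at least $s$ with probability at
least $n^{-d}$. For some fixed terminals $a,b$, this happens with probability at
least $n^{-d}|\Lambda_m|^{-2}$. That event depends only on the part of
$\Lambda_m$ between the hyperplanes through $a$ and $b$.

Take $i$ successive translates of this event by $b-a+\nu$, and require
$\ell_e\le D$ on the edges that join consecutive terminals. All these events are
independent. So, with probability at least $n^{-2di}$, a given box of side $Cim$
contains a spine of value at least $i(s-D)$.

Choose $i=\lfloor\log L/(4\log n)\rfloor$. The probability is then at least
$L^{-d/2}$, and $\Lambda_L$ contains $L^{d-o(1)}$ disjoint such boxes. By
\eqref{e:T} and the Borel--Cantelli lemma, almost surely
\[
\liminf_{L\to\infty}\frac{T_L}{\log L}\ge\frac{s_j-D}{4\log n_j}.
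\]
The right side tends to infinity with $j$. This completes the proof of
Theorem~\ref{main}.\qed

\section{An application}\label{s:app}

Give the sites of $\ZZ^d$ bounded i.i.d.\ scores $X_x$, with $\PP(X_x>0)>0$. An
\emph{animal} is a finite connected set, and its \emph{weight} is the sum of its
scores. Let $N_j$ be the largest weight of an animal of $j$ sites that contains
the origin. Let $G_L$ be the largest weight of an animal in $\Lambda_L$.

Dembo, Gandolfi and Kesten \cite{DGK} proved that $N_j/j$ converges almost
surely to a constant $N$. They showed that $G_L$ is of order $\log L$ if $N<0$,
and of order $L^d$ if $N>0$. In the critical case $N=0$, Hammond \cite{Ha}
bounded $G_L$ above by $L$ times a power of $\log L$. We show that the
logarithmic phase does not include the critical case.

\begin{theorem}\label{animals}
Let $d\ge2$ and $N=0$. With $\gamma>1$ as in Theorem~\ref{main}, almost surely
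$G_L\ge(\log L)^\gamma$ for all large $L$.
\end{theorem}

\begin{proof}
Call an animal an \emph{$n$-animal} if its diameter is in $[n,2n]$ and its
weight is at least $-1$. We first show that, for all large $n$,
\begin{equation}\label{e:animal}
\PP(\text{the origin belongs to an $n$-animal})\ge n^{-A}.
\end{equation}
We use Martin's bound \cite{Ma}: for i.i.d.\ Bernoulli scores with parameter
$p$, the constant $N$ is at most $C(d)\,p^{1/d}$.

Suppose that \eqref{e:animal} fails. Tile $\ZZ^d$ by cubes of side $n$, and call
a cube bad if it meets an $n$-animal. This has probability at most $n^{d-A}$.
The cubes split into $6^d$ classes, in each of which they are bad independently.
Apply Martin's bound to each class. Almost surely, for all large $t$, every
connected family of $t$ cubes that covers the origin has at most
$Cn^{d+1-2B}t\le t/n$ sites in bad cubes.

Take an animal through the origin that meets $t$ cubes, and root a spanning tree
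of it. Choose a vertex, as far from the root as possible, whose subtree has
diameter at least $n$. That subtree has diameter at most $2n$. Cut it off and
repeat. This partitions the animal into at least $3^{-d}t-1$ pieces with
diameters in $[n,2n]$, and a remainder of at most $n^d$ sites. The pieces of
weight at least $-1$ lie in bad cubes, so together they have at most $t/n$
sites. The total weight is therefore at most
\[
-3^{-d}t+Ct/n+Cn^d.
\]
The animal has at most $n^dt$ sites. For large $n$ we conclude that $N<0$, a
contradiction. This proves \eqref{e:animal}.

Now read ``animal with two marked sites'' for ``spine'', and ``weight'' for
``value''. Then \eqref{e:T} holds with $G_L$ in place of $T_L$.
Lemma~\ref{l:base} follows from \eqref{e:animal}, and a segment of positive
scores gives $Q(m,s)>0$ for large $m$.

The proof of Lemma~\ref{l:ball} shows that, with probability at least
$cm^{-d}Q(m,s)$, the ball $\cB$ contains an animal through $y$ of weight at
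least $s-C_0$. Indeed, place the first terminal of a bridge at $y'$ and add the
path to $y$, whose scores are bounded. Use this event to define charged sockets.

Lemma~\ref{l:attach} is replaced by the fact that the weights of disjoint
adjacent animals add. With these substitutions, the proof of Lemma~\ref{l:main}
and the deduction of \eqref{e:main} are unchanged.
\end{proof}

\end{document}
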